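# A short proof of the classification of centrally free actions of amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nishihara classified centrally free actions on factors, and proved 2-cohomology vanishing, for amenable locally compact groups with a compact open subgroup. We give short proofs of both theorems, including the uniqueness of strictly outer actions on the hyperfinite II₁ factor. Random sampling replaces the noncommutative tower construction, and the classification no longer depends on 2-cohomology vanishing or on earlier classification theorems. For centrally free actions, the proofs apply to every second countable amenable locally compact group.

## 1. Introduction

Groups are locally compact and second countable, $M$ is a factor with separable predual, and $R$ is the hyperfinite II₁ factor.

An *action* is a continuous homomorphism $\alpha\colon G\to\operatorname{Aut}(M)$. An *$\alpha$-cocycle* is a continuous map $v\colon G\to\mathcal U(M)$ with $v_{gh}=v_g\alpha_g(v_h)$; we write $\alpha^v_g=\operatorname{Ad}v_g\circ\alpha_g$. A *cocycle action* is a pair $(\alpha,u)$ of Borel maps, into $\operatorname{Aut}(M)$ and $\mathcal U(M)$, with
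$$\alpha_g\alpha_h=\operatorname{Ad}u_{g,h}\circ\alpha_{gh},\qquad u_{g,h}u_{gh,k}=\alpha_g(u_{h,k})u_{g,hk},\qquad u_{g,1}=u_{1,g}=1.$$
We call $u$ a *coboundary* if some Borel map $v\colon G\to\mathcal U(M)$ satisfies
$$\partial v(g,h):=v_g\alpha_g(v_h)u_{g,h}v_{gh}^*=1\qquad(g,h\in G).$$
A (cocycle) action is *centrally free* if $G$ acts faithfully on the equicontinuous central sequence algebra $M_{\omega,\alpha}$, recalled in §2. It is *strictly outer* if $M'\cap(M\rtimes G)=\mathbb C$.

**Theorem 1.** *Let $\alpha,\beta$ be centrally free actions of an amenable group $G$ on $M$, with $\beta_g\alpha_g^{-1}\in\overline{\operatorname{Int}}(M)$ for all $g$. Then $\beta=\theta\alpha^v\theta^{-1}$ for some $\theta\in\overline{\operatorname{Int}}(M)$ and some $\alpha$-cocycle $v$. One can choose $v$ trivial on any given compact subgroup.*

**Theorem 2.** *If $G$ has a compact open subgroup, every strictly outer action of $G$ on $R$ is centrally free. If $G$ is also amenable, any two such actions are cocycle conjugate.*

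**Theorem 3.** *Let $\mathcal{VC}$ be the class of groups for which the 2-cocycle of every centrally free cocycle action on a factor is a coboundary. Then $\mathcal{VC}$ contains all amenable groups. It is closed under countable amalgamated free products over a common compact open subgroup.*

### Previous results

For discrete amenable groups the theory is due to Connes [C1], Jones [Jo] and Ocneanu [Oc]. Masuda [Ma1, Ma2] simplified the classification using the Evans–Kishimoto intertwining argument [EK]. Popa [Po] proved 2-cohomology vanishing for free cocycle actions on all II₁ factors.

Masuda and Tomatsu classified minimal actions of compact groups on $R$ [MT1] and Rohlin flows [MT2]. Rohlin actions of abelian groups were classified by Shimada [Sh], and those of compact groups by Nishihara [N1].

For groups with a compact open subgroup, Theorems 1–3 are due to Nishihara [N2, Theorems A and B, and §2.2]. Houdayer and Marrakchi [HM] give another route from strict outerness to the Rohlin property for amenable groups of this kind, through bicentralizers. They list the uniqueness of Rohlin actions of general amenable groups as open [HM, Conjecture H].

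### What is new

The classification proof in [N2] uses:

- the classification and cohomology vanishing theorems for compact groups from [N1];
- Popa's local quantization and maximality arguments, to build Rohlin towers;
- quantitative 1- and 2-cohomology vanishing, followed by an intertwining induction;
- the uniqueness theorem of [MT1], for the statement about $R$.

We use none of these results. Our proof has three steps.

1. The central limit theorem puts a commutative $G$-space $X$ inside $M_{\omega,\alpha}$. Sampling until one first hits a Følner set gives an almost equivariant map $X\to G$ (§3).
2. One lemma replaces unitary-valued functions on $X$ by unitaries of $M$ (§4).
3. Two explicit functions on $X$ show that a natural map is dense and nearly open. Theorem 1 follows by nesting open balls (§5).

The same two tools give Theorem 3 (§6). Theorem 2 is proved directly from hyperfiniteness (§7).

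As a by-product, Theorem 1 and the first assertion of Theorem 3 need no compact open subgroup. To our knowledge they are new in this generality. We do not revisit the results on inclusions in [N2, §5].

**Sources of ideas.** The use of the central limit theorem comes from Nishihara's treatment of compact groups [N2, §2.1]. The sampling is the "min-hash" coupling [Br], applied to a cross section as in [Fo]. The explicit formulas are versions of Shapiro's lemma, as in [Oc]. The nested balls are a topological form of [EK]. The amalgamation argument is that of [Po, N2]. Section 7 is an elementary argument by weak containment of bimodules, a method going back to [C2] and used equivariantly in [HM, Theorem F].

## 2. Conventions

Let $H=L^2(M)$ be the standard $M$-bimodule. The group $\operatorname{Aut}(M)$ acts unitarily on $H$, with $\theta(a\xi b)=\theta(a)\theta(\xi)\theta(b)$ and $\operatorname{Ad}w(\xi)=w\xi w^*$. Its usual Polish topology is that of pointwise convergence on $H$ [Ha].

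Fix a faithful normal state $\varphi$ with positive vector $\Omega\in H$. The norm $\|x\|^\sharp=(\|x\Omega\|^2+\|\Omega x\|^2)^{1/2}$ defines the $*$-strong topology on bounded sets, and $\mathcal U(M)$ is complete for it.

Fix a free ultrafilter $\omega$ on $\mathbb N$. In §§2–4, limits over $n$ are along $\omega$, and $\xi_n\approx\eta_n$ means $\|\xi_n-\eta_n\|\to0$. To prove that bounded functions $F_n$ on a compact space converge uniformly to a continuous $F$, it suffices to check that $F_n(t_n)\to F(\lim t_n)$ for every sequence $(t_n)$.

A bounded sequence $(x_n)$ in $M$ is *centralizing* if $x_n\xi\approx\xi x_n$ for all $\xi\in H$. These sequences, modulo the $*$-strongly null ones, form the von Neumann algebra $M_\omega$. It has a faithful normal trace given by $\tau(x)1=\text{weak-}\lim x_n$. Finite partitions of unity in $M_\omega$ lift to sequences of partitions of unity in $M$ [C1, Oc].

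If $(x_n)$ is centralizing, $a_n\to a$ in $\mathcal U(M)$, and $\xi_n\to\xi$, then
$$a_nx_n\xi_n\approx a\xi x_n\approx x_na\xi. \tag{1}$$

Let $(\alpha,u)$ be a cocycle action. Call a compact set $L\subset G$ *good* for $x=(x_n)\in M_\omega$ if $\alpha|_L$ is continuous and
$$\|\alpha_{g_n}(x_n)-\alpha_g(x_n)\|^\sharp\to0\quad\text{whenever }g_n\in L,\ g_n\to g. \tag{2}$$
This is the sequential form of $\omega$-equicontinuity on $L$. Singletons, compact subsets of good sets, and finite unions of good sets are good.

By definition, $x\in M_{\omega,\alpha}$ if countably many good sets cover almost all of $G$. We use the basic properties of this definition [MT2, §3; N2, §1.3]:

- $M_{\omega,\alpha}$ is a von Neumann algebra on which $\alpha$ induces a continuous trace-preserving action.
- If $\alpha$ is an action, every compact set is good for every $x\in M_{\omega,\alpha}$.

By (1) and Lusin's theorem, replacing $\alpha_g$ by $\operatorname{Ad}v_g\circ\alpha_g$, with $v$ Borel, changes neither $M_{\omega,\alpha}$ nor the action on it. So central freeness passes to such perturbations. It also passes to conjugates, to open subgroups and, for actions, to closed subgroups.

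We write $|S|$ for left Haar measure. Amenability enters only through the Følner condition [EG]: for compact $F\subset G$ and $\varepsilon>0$, there is a compact $S$ with $|S\triangle gS|<\varepsilon|S|$ for all $g\in F$.

## 3. A Rohlin lemma

In §§3–4, $(\alpha,u)$ is a centrally free cocycle action of $G$ on $M$.

**Lemma 3.1.** *There is a faithful continuous action of $G$ on a compact metrizable space $Y$, with an invariant probability measure of full support, such that $L^\infty(Y^{\mathbb N})$ embeds in $M_{\omega,\alpha}$, preserving the action and the trace.*

*Proof.* By central freeness and second countability, there are self-adjoint elements $x^1,x^2,\ldots\in M_{\omega,\alpha}$ of trace zero such that every $g\ne1$ moves one of them. Choose self-adjoint representatives $(x^k_n)_n$. Choose sets $L_1\subset L_2\subset\cdots$, good for all the $x^k$, with conull union.

For each $N$ we will choose $N^2$ indices $n_{l,j}$ and put
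$$U_N^{k,l}=\prod_{j=1}^N\exp\big(ix^k_{n_{l,j}}/\sqrt N\big)\quad(l\le N),\qquad U_N^{k,l}=1\quad(l>N).$$
A *moment* is one of the countably many functions
$$(g_1,\dots,g_r)\mapsto\varphi\Big(\prod_{s=1}^r\alpha_{g_s}(U_N^{k_s,l_s})^{e_s}\Big),\qquad e_s=\pm1.$$
Suppose all $l_s\le N$, and write $y_s=e_s\alpha_{g_s}(x^{k_s})$. Let one index $n_{l,j}$ tend to $\omega$, keeping the others fixed. By (1) and (2), the factors involving this index can be moved to the left and then replaced by the scalar
$$t_l=\tau\Big(\prod_{s:\,l_s=l}e^{iy_s/\sqrt N}\Big)=1-\frac1{2N}\Big\|\sum_{s:\,l_s=l}y_s\Big\|_2^2+O(N^{-3/2}).$$
This convergence is uniform on $L_N^r$, and the constant in the error term does not depend on the $g_s$. As the indices tend to $\omega$ one after another, the moment therefore tends uniformly on $L_N^r$ to $\prod_lt_l^N$. In the same iterated limit, $\|U_N^{k,l}\xi-\xi U_N^{k,l}\|\to0$ for each $\xi\in H$.

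Fix the indices so that these limits are attained within $1/N$ in the following finitely many cases: those of the first $N$ moments that have all $l_s\le N$, and the commutators with $k,l\le N$ and $\xi$ among the first $N$ terms of a dense sequence in $H$.

Then $U^{k,l}=(U_N^{k,l})_N$ is centralizing. As $N\to\infty$, each moment converges uniformly on every $L_j^r$ to
$$\prod_l\exp\Big(-\frac12\Big\|\sum_{s:\,l_s=l}e_s\alpha_{g_s}(x^{k_s})\Big\|_2^2\Big). \tag{3}$$
The case $r=2$ shows that every $L_j$ is good for $U^{k,l}$. Thus $U^{k,l}\in M_{\omega,\alpha}$. By continuity, (3) equals $\tau(\prod_s\alpha_{g_s}(U^{k_s,l_s})^{e_s})$ for all $g_s\in G$.

By (3), the multiplicative commutator of any two of the unitaries $\alpha_g(U^{k,l})$ has trace $1$, so they commute. Also by (3), the invariant algebras
$$A_l=\{\alpha_g(U^{k,l}):g\in G,\ k\ge1\}''$$
are independent equivariant copies of $A_1$, and $G$ acts faithfully on $A_1$. Take for $Y$ the spectrum of the unital C\*-algebra generated by the elements $\int f(g)\alpha_g(U^{k,1})\,dg$, for $f\in L^1(G)$ and $k\ge1$, with the measure given by $\tau$. ∎

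Let $X=Y^{\mathbb N}$, with product measure $\mu$. For a Borel map $c\colon X\to G$, put
$$\delta_c(g)=\mu\{x:c(g^{-1}x)\ne g^{-1}c(x)\}.$$

**Lemma 3.2.** *Let $F,S\subset G$ be compact, with $|S|>0$. There is a Borel map $c\colon X\to S$, uniformly distributed on $S$, such that*
$$\delta_c(g)\le|S\triangle gS|/|S|\qquad(g\in F).$$

*Proof.* Regroup the coordinates to write $X=Z^{\mathbb N}$, where $Z=Y^{\mathbb N}$. The sequences that are dense in $Y$ form an invariant conull Borel set $Z_0\subset Z$. The action on $Z_0$ is free, because the action on $Y$ is faithful.

*A sparse random subset of $G$.* Let $C$ be a compact symmetric neighbourhood of $1$ containing $(S\cup FS)^{-1}(S\cup FS)$. Call a Borel set $E\subset G$ *small* if $E^{-1}E\subset C$.

By compactness, a point of $Z_0$ has a compact neighbourhood $B\subset Z$ with $gB\cap B=\emptyset$ for all $g\in C^2\setminus\operatorname{int}C$. Hence "$z'\in Cz$" is a closed equivalence relation on $B$. It has a Borel transversal: write $B$ as a continuous image of the Cantor set, and pick in each class the image of its least preimage. Let $T$ be the part of this transversal in $Z_0$, and set
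$$\Lambda(z)=\{g\in G:g^{-1}z\in T\}.$$
Then $\Lambda(gz)=g\Lambda(z)$. By freeness, $\Lambda(z)$ meets a small set $E$ in at most one point. By the Lusin–Souslin theorem, this point is a Borel function of $z$ on the Borel set $ET$.

The measure $E\mapsto\int_Z\#(\Lambda(z)\cap E)\,dz$ is left invariant and locally finite. It is nonzero, since $\Lambda(z)\ne\emptyset$ for $z\in B\cap Z_0$. So it is a Haar measure.

*The first hit.* For small $E$ with $|E|>0$ and $x=(z_1,z_2,\dots)\in X$, let $c_E(x)$ be the point of the first nonempty set $\Lambda(z_j)\cap E$. This is defined almost everywhere and is uniformly distributed on $E$.

Take $c=c_S$. For $g\in F$, put $E=S\cup gS$. If $c_E(x)\in S\cap gS$, then
$$c_S(x)=c_E(x)=c_{gS}(x)=g\,c_S(g^{-1}x).$$
The complementary event has probability $|S\triangle gS|/|S\cup gS|$. ∎

## 4. The transfer lemma

Regard $L^\infty(X)$ as a subalgebra of $M_{\omega,\alpha}$. Let $W_1,\dots,W_r\colon X\to\mathcal U(M)$ be Borel. A *test* is a number
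$$\Big(\int_X\big\|\,y\,\alpha_g\big(A(g^{-1}x)\,\xi\,B(g^{-1}x)\big)-A'(x)\,\eta\,B'(x)\big\|^2d\mu(x)\Big)^{1/2}, \tag{4}$$
where each of $A,B,A',B'$ is one of $1,W_j,W_j^*$. Its *parameters* are $(g,y,\xi,\eta)\in G\times\mathcal U(M)\times H\times H$.

**Lemma 4.1.** *Fix a compact set of parameters and $\varepsilon>0$. If $\alpha$ is an action, there are $w_1,\dots,w_r\in\mathcal U(M)$ such that replacing each $W_j$ by the constant $w_j$ changes every test by less than $\varepsilon$. For a cocycle action, the same holds for $g$ outside a subset of $G\setminus\{1\}$ of Haar measure less than $\varepsilon$.*

*Proof.* Approximate the $W_j$ pointwise by Borel maps with finitely many values. The isometries $\xi\mapsto A\xi B$ from $H$ to $L^2(X,H)$ then converge strongly, hence uniformly on compact sets. So we may assume that $W_j=e^{ih_{j,q}}$ on the pieces $X_q$ of a finite partition, with $h_{j,q}\in M$ self-adjoint.

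Lift $(1_{X_q})_q$ to partitions of unity $(p_{q,n})_q$ in $M$, and put
$$w_{j,n}=\exp\Big(i\sum_qp_{q,n}h_{j,q}p_{q,n}\Big).$$
For $p=p_{q,n}$, $h\in M$ and $\zeta\in H$, we have $(php)\,p\zeta\approx p\,h\zeta$ and $\zeta p\,(php)\approx\zeta h\,p$. Summing the exponential series gives
$$a_n\xi b_n\approx\sum_qp_{q,n}A_q\xi B_q.$$
Here $a_n,b_n\in\{1,w_{j,n},w_{j,n}^*\}$ correspond to $A,B$, and $A_q,B_q$ are the values of $A,B$ on $X_q$.

Let $L$ be good for all the $1_{X_q}$, and let $(g_n,y_n,\xi_n,\eta_n)\to(g,y,\xi,\eta)$ with $g_n\in L$. By (1) and (2),
$$y_n\alpha_{g_n}(a_n\xi_nb_n)\approx\sum_q\alpha_g(p_{q,n})\,y\,\alpha_g(A_q\xi B_q).$$
Its inner product with $a_n'\eta_nb_n'$ therefore tends to
$$\sum_{q,q'}\mu(gX_q\cap X_{q'})\,\big\langle y\,\alpha_g(A_q\xi B_q),\,A'_{q'}\eta B'_{q'}\big\rangle.$$
This is the inner product in $L^2(X,H)$ of the two terms in (4). Their norms are $\|\xi\|$ and $\|\eta\|$, whichever unitaries are used.

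Hence the tests of $(w_{j,n})_j$ converge to those of $(W_j)_j$, uniformly on compact sets of parameters with $g\in L$. For an action, $L$ can be any compact set. In general, $L$ can be chosen to contain $1$ and all but measure $<\varepsilon$ of a given compact set. ∎

## 5. Proof of Theorem 1

Let $\mathcal A$ be the space of actions $\gamma$ with $\gamma_g\alpha_g^{-1}\in\overline{\operatorname{Int}}(M)$ for all $g$. Give $\mathcal A$ and the cocycle spaces $Z^1(\gamma)$ the metrizable topology of uniform convergence on compact sets.

The space $P_\gamma=\overline{\operatorname{Int}}(M)\times Z^1(\gamma)$ is completely metrizable, and the map
$$\pi_\gamma\colon P_\gamma\to\mathcal A,\qquad\pi_\gamma(\theta,v)=\theta\gamma^v\theta^{-1},$$
is continuous. For open $O\subset P_\gamma$, let $O^+$ be the interior of the closure of $\pi_\gamma(O)$.

**Lemma 5.1.** *Let $\gamma\in\mathcal A$ be centrally free.*

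*(a) The conjugates of $\gamma$ by inner automorphisms are dense in $\mathcal A$.*

*(b) $\pi_\gamma(O)\subset O^+$ for every open $O\subset P_\gamma$.*

*Proof.* We apply §§3–4 to $\gamma$. Let $F\subset G$ be compact, let $\Xi\subset H$ be a finite set of unit vectors, and let $\varepsilon>0$. The Følner condition and Lemma 3.2 give a compact $S$ and a map $c\colon X\to S$ with $2\delta_c(g)^{1/2}<\varepsilon$ on $F$. Below, $g$ ranges over $F$ and $\xi$ over $\Xi$.

(a) Let $\gamma'\in\mathcal A$, and put $\Theta_x=\gamma_{c(x)}(\gamma'_{c(x)})^{-1}$. Whenever $c(g^{-1}x)=g^{-1}c(x)$, we have $\gamma_g\Theta_{g^{-1}x}=\Theta_x\gamma'_g$. Thus
$$\Big(\int\|\gamma_g\Theta_{g^{-1}x}\xi-\Theta_x\gamma_g'\xi\|^2d\mu(x)\Big)^{1/2}<\varepsilon.$$
Each $\Theta_x$ is approximately inner. So $\Theta$ is a pointwise limit of maps $\operatorname{Ad}W$, with $W$ Borel and valued in a countable dense subset of $\mathcal U(M)$. The associated isometries $H\to L^2(X,H)$ converge uniformly on compact sets.

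For a suitable $W$, the inequality therefore holds with $\operatorname{Ad}W$ in place of $\Theta$ and $2\varepsilon$ in place of $\varepsilon$. Its left side is now a test, with $\eta=\gamma'_g\xi$. Lemma 4.1 gives $w\in\mathcal U(M)$ with
$$\|(\operatorname{Ad}w^*\circ\gamma_g\circ\operatorname{Ad}w)\xi-\gamma'_g\xi\|=\|\gamma_g(w\xi w^*)-w(\gamma'_g\xi)w^*\|<3\varepsilon.$$

(b) Let $(\theta,v)\in O$ and $\gamma'=\pi_\gamma(\theta,v)$. The continuous map
$$P_{\gamma'}\to P_\gamma,\qquad(\theta',v')\mapsto(\theta'\theta,\ \theta^{-1}(v')v),$$
sends $(\mathrm{id},1)$ to $(\theta,v)$, and its composition with $\pi_\gamma$ is $\pi_{\gamma'}$. Since $\gamma'$ is centrally free, it suffices to prove that $\gamma\in O^+$ when $(\mathrm{id},1)\in O$.

Choose $F,\Xi,\varepsilon$ so that $O$ contains every $(\theta,v)$ satisfying $\|\theta\xi-\xi\|<2\varepsilon$ and $\|v_g\xi-\xi\|<2\varepsilon$. With $S,c$ as above, consider the open neighbourhood of $\gamma$
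$$\mathcal V=\Big\{\gamma'\in\mathcal A:\ \max_{s\in S,\ \xi\in\Xi}\|\gamma'_s\gamma_s^{-1}\xi-\xi\|<\varepsilon\Big\}.$$
Inner conjugates are cocycle perturbations. So by (a), it suffices to show that every $\gamma^z\in\mathcal V$, with $z\in Z^1(\gamma)$, lies in $\pi_\gamma(O)$.

Put $W(x)=z_{c(x)}$. Then $\|W(x)\xi W(x)^*-\xi\|<\varepsilon$ for all $x$. Moreover,
$$z_g\gamma_g(W(g^{-1}x))=W(x)$$
outside a set of measure $\delta_c(g)$. Lemma 4.1, with parameters $(1,1,\xi,\xi)$ and $(g,z_g,\gamma_g^{-1}\xi,\xi)$, gives a unitary $w$ with
$$\|w\xi w^*-\xi\|<2\varepsilon,\qquad\|z_g\gamma_g(w)\xi-w\xi\|<2\varepsilon.$$
Set $v_g=w^*z_g\gamma_g(w)$. Then $(\operatorname{Ad}w,v)\in O$ and $\pi_\gamma(\operatorname{Ad}w,v)=\gamma^z$. ∎

**Lemma 5.2.** *Let $\gamma$ be a centrally free action of a compact group $K$. Every $\gamma$-cocycle $z$ has the form $z_k=w\gamma_k(w^*)$ with $w\in\mathcal U(M)$.*

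*Proof.* Lemma 3.2 with $F=S=K$ gives $c$ with $\delta_c=0$. For $w\in\mathcal U(M)$, put
$$D(w)=\sup_k\|z_k\gamma_k(w)-w\|^\sharp,\qquad W(x)=z_{c(x)}\gamma_{c(x)}(w).$$
Then $\|W(x)-w\|^\sharp\le D(w)$, and for each $k$ we have $z_k\gamma_k(W(k^{-1}x))=W(x)$ almost everywhere.

Multiplying the two differences by $\Omega$, on either side, produces tests; for instance, $\Omega z_k\gamma_k(W)=\gamma_k(\gamma_k^{-1}(\Omega z_k)W)$. So for every $\varepsilon>0$, Lemma 4.1 gives a unitary $w'$ with
$$D(w')<\varepsilon,\qquad\|w'-w\|^\sharp<D(w)+\varepsilon.$$
Iterating with $\varepsilon=2^{-n}$ yields a Cauchy sequence in $\mathcal U(M)$. Its limit $w$ satisfies $z_k\gamma_k(w)=w$. ∎

*Proof of Theorem 1.* Call open sets $O\subset P_\alpha$ and $O'\subset P_\beta$ *matched* if $O^+\cap O'^+\ne\emptyset$. By Lemma 5.1(a), $P_\alpha$ and $P_\beta$ are matched.

If $O,O'$ are matched, the open set $O'^+$ contains $\pi_\alpha(p)$ for some $p\in O$. By Lemma 5.1(b), every open ball about $p$ is matched with $O'$. The same holds with the two sides exchanged.

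Shrinking the sides alternately gives matched balls $O_n,O_n'$ whose radii, for complete metrics, tend to zero, and each of which has closure inside its predecessor. They shrink to points $p,p'$. Continuity gives $\pi_\alpha(p)=\pi_\beta(p')$. Rearranging this equality gives $\beta=\theta\alpha^v\theta^{-1}$ with $(\theta,v)\in P_\alpha$.

Finally, let $K<G$ be compact. By Lemma 5.2, $v_k=w\alpha_k(w^*)$ on $K$. Replace $\theta$ by $\theta\circ\operatorname{Ad}w$ and $v_g$ by $w^*v_g\alpha_g(w)$. ∎

## 6. Proof of Theorem 3

Let $(\alpha,u)$ be a centrally free cocycle action of an amenable group $G$. On a properly infinite algebra, every 2-cocycle of every group is a coboundary [Su, Theorem 4.1.3]. So, as in [N2], we may assume that $M$ is finite, and we view $M\subset H$.

Let $\lambda_g$ be the canonical unitaries of $M\rtimes_{\alpha,u}G$. Fix a probability measure $\rho$ on $G$ equivalent to Haar measure.

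**One improvement step.** Let $a\colon G\to\mathcal U(M)$ be Borel and put $s_g=a_g\lambda_g$, so that $\partial a(g,h)=s_gs_hs_{gh}^*$. For $c\colon X\to S$ as in Lemma 3.2, define $V_g(x)\in\mathcal U(M)$ by
$$V_g(x)\lambda_g=s_{c(x)}\,s_{g^{-1}c(x)}^*.$$
Consider the bounded functions
$$d_V(g)=\int\|V_g(x)-a_g\|_2^2\,d\mu(x),$$
$$e_V(g,h)=\int\big\|u_{g,h}^*\alpha_g(V_h(g^{-1}x)^*)-V_{gh}(x)^*V_g(x)\big\|_2^2\,d\mu(x).$$
For a map $b$ that does not depend on $x$, the second formula gives $e_b=\|\partial b-1\|_2^2$.

If $c(g^{-1}x)=g^{-1}c(x)$, then $V_g(x)\lambda_g\,V_h(g^{-1}x)\lambda_h$ telescopes to $V_{gh}(x)\lambda_{gh}$, so the integrand of $e_V$ vanishes. Also, $V_g(x)=\partial a(g,g^{-1}c(x))^*a_g$. Hence
$$e_V(g,h)\le4\delta_c(g)\ \text{ for all }h,\qquad d_V(g)=\frac1{|S|}\int_Se_a(g,g^{-1}t)\,dt. \tag{5}$$

There are Borel maps $b\colon G\to\mathcal U(M)$ with $d_b,e_b$ arbitrarily close to $d_V,e_V$ in $\rho$- and $\rho\times\rho$-measure. To see this, approximate $g\mapsto V_g\in L^2(X,H)$ pointwise by Borel maps taking finitely many unitary values $W_1,\dots,W_r$. For such a map, $d$ and $e$ are squares of tests. Their parameters lie in a compact set outside a set of arbitrarily small measure, so Lemma 4.1 applies.

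**Iteration.** Choose in advance maps $c_n\colon X\to S_n$ as in Lemma 3.2 with $\int4\delta_{c_n}\,d\rho<4^{-n}$. Let $\nu_n$ be the law of $(g,g^{-1}t)$, where $g$ has law $\rho$ and $t$ is independent and uniform on $S_n$. Then $\nu_n\ll\rho\times\rho$.

Start with $a^1=1$. The improvement step, applied to $a^n$ and $c_n$, gives $a^{n+1}$ with
$$\int e_{a^{n+1}}\,d\nu<4^{-n}\qquad\text{for }\nu=\rho\times\rho\text{ and }\nu=\nu_{n+1},$$
$$\int\|a_g^{n+1}-a_g^n\|_2^2\,d\rho(g)<\int e_{a^n}\,d\nu_n+4^{-n}.$$
For $n\ge2$, the last bound is less than $5\cdot4^{-n}$. So $a^n$ converges almost everywhere to a Borel map $a\colon G\to\mathcal U(M)$, and $\partial a=1$ almost everywhere.

It remains to remove the null set. Put $s_g=a_g\lambda_g$. For each fixed $g$, we have $s_{ghk}s_{hk}^*=s_{gh}s_h^*$ for almost all $(h,k)$. So $s_{gh}s_h^*$ has an essentially constant value $\sigma_g\in\mathcal U(M)\lambda_g$. The map $\sigma_g=\int s_{gh}s_h^*\,d\rho(h)$ is Borel, and telescoping gives $\sigma_g\sigma_{g'}=\sigma_{gg'}$ for all $g,g'$. Thus $v_g=\sigma_g\lambda_g^*$ satisfies $\partial v=1$ everywhere.

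**Amalgams.** Let $G=*_KG_i$, with $G_i\in\mathcal{VC}$ and $K$ compact open, and let $(\alpha,u)$ be a centrally free cocycle action of $G$ on any factor $M$.

Each $G_i$ is open. So there are Borel, hence continuous, homomorphisms $\sigma^i$ on $G_i$ with $\sigma^i_g\in\mathcal U(M)\lambda_g$. The map $k\mapsto\sigma^i_k(\sigma^1_k)^*$ is a cocycle for the centrally free action $\operatorname{Ad}\sigma^1_k|_M$ of $K$. By Lemma 5.2, after conjugating each $\sigma^i$ by a unitary of $M$, they all agree on $K$.

They then extend to a homomorphism $\sigma$ on $G$, with $\sigma_g\in\mathcal U(M)\lambda_g$. It is continuous because $K$ is open. Hence $u$ is a coboundary. ∎

## 7. Proof of Theorem 2

The second assertion follows from the first and Theorem 1, since $\operatorname{Aut}(R)=\overline{\operatorname{Int}}(R)$.

Let $\alpha$ be strictly outer, and let $K$ be a compact open subgroup, with $|K|=1$. Write $H=L^2(R,\tau)$ and $P=R^K$. Let $\ell$ be the left regular representation of $G$.

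Fix $g_0\ne1$. Choose a continuous $f\ge0$ on $G$, with $\|f\|_2=1$, supported in $K$ and so close to $1$ that
$$\kappa:=\|(\ell_{g_0}-1)(f*f)\|_2^2>0.$$
Put $\alpha_f=\int f(k)\alpha_k\,dk$ and $D=(\alpha_{g_0}-1)\alpha_f\in B(H)$. We will construct almost central elements on which $D$ is not small.

**Step 1: averaging over $\mathcal U(P)$.** Represent $R\rtimes G$ on $L^2(G,H)$ by
$$(x\zeta)(h)=x\zeta(h),\qquad(\lambda_g\zeta)(h)=\alpha_g(\zeta(g^{-1}h)).$$
By strict outerness, $Q=(R\cup\lambda(K))''$ is a factor. It preserves $L^2(K,H)$ and its subspace $H$ of constant functions. Being a factor, $Q$ acts faithfully on $H$. In particular,
$$L^2(K,H)\ \text{ embeds as a $Q$-module in }\ H\oplus H\oplus\cdots. \tag{6}$$
The commutant of $Q|_H$ consists of the right multiplications by $P$.

Suppose $z\in R$ satisfies $z\alpha_g(y)=yz$ for all $y\in P$. The operator $\xi\mapsto\alpha_g(\xi)z^*$ commutes with right multiplication by $P$, so it equals $T|_H$ for some $T\in Q$. Since $Tx=\alpha_g(x)T$ for $x\in R$, strict outerness gives $T\in\mathbb C\lambda_g$. If $g\in K$, it follows that $z$ is scalar. If $g\notin K$, then $\lambda_gH\perp H$, so $z=0$.

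Now apply the mean ergodic theorem to the direct sum, over $gK\in G/K$, of the representations $z\mapsto wz\alpha_g(w^*)$ of $\mathcal U(P)$ on $H$. For $z\in R$, the limit of the averages lies in $R$, so the preceding paragraph identifies it. We obtain a net of finitely supported probability measures on $\mathcal U(P)$ along which
$$\mathbb E_w[w^*z\alpha_g(w)]\to1_K(g)\tau(z)1\quad\text{in }H. \tag{7}$$
The convergence is uniform for $(g,z)$ in compact subsets of $G\times H$, since compact subsets of $G$ meet only finitely many cosets.

**Step 2: approximating a coefficient.** To a finite family $(\xi_j)$ in $R$, associate the function
$$\Phi(a,b,g)=\sum_j\langle a\alpha_g(\xi_j)b,\xi_j\rangle\qquad(a,b\in R,\ g\in G).$$
These functions form a convex cone. Let $\mathcal C$ be its closure under convergence that is pointwise in $a,b$ and locally uniform in $g$. We claim that
$$\tau(ab)\langle\ell_gf,f\rangle\in\mathcal C. \tag{8}$$

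Give $H\otimes H$ the bimodule structure $a(x\otimes y)b=ax\otimes yb$ and the diagonal action. For $\zeta=\sum_jx_j\otimes y_j$ with $x_j,y_j\in R$, and $w\in\mathcal U(P)$, put $\xi=\sum_jx_jwy_j$. Then
$$\langle a\alpha_g(\xi)b,\xi\rangle=\sum_{j,l}\tau\big(w^*\,x_l^*a\alpha_g(x_j)\,\alpha_g(w)\,\alpha_g(y_j)by_l^*\big).$$
Averaging over $w$ and using (7) gives
$$1_K(g)\langle a\alpha_g(\zeta)b,\zeta\rangle\in\mathcal C.$$
By density, this holds for all $\zeta\in H\otimes H$. By (6), it also holds for all $\zeta\in L^2(K,H)\otimes H=L^2(K,H\otimes H)$, on which $k\in K$ acts by $\lambda_k\otimes\alpha_k$.

Take increasing matrix subalgebras generating $R$, with trace-preserving expectations $E_n$ and matrix units $e^n_{ij}$. The vectors $\zeta_n=\sum_{i,j}e^n_{ij}\otimes e^n_{ji}$ satisfy
$$\langle a\zeta_nb,\zeta_n\rangle=\tau(E_n(a)E_n(b)).$$
The choice $\zeta(k)=f(k)\alpha_k(\zeta_n)$ therefore shows that $\mathcal C$ contains
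$$\int_Kf(g^{-1}k)f(k)\,\tau\big(E_n(\alpha_k^{-1}(a))\,E_n(\alpha_k^{-1}(b))\big)\,dk.$$
Letting $n\to\infty$ proves (8).

**Step 3: normalizing the families.** Take a net of families $(\xi_j)$ whose functions $\Phi$ converge to (8). Expanding the squares gives
$$\sum_j\|[a,\xi_j]\|_2^2\to0\quad(a=a^*\in R),\qquad\sum_j\|D\xi_j\|_2^2\to\kappa. \tag{9}$$
Also, $\sum\xi_j\xi_j^*$ and $\sum\xi_j^*\xi_j$ tend to $1$ weakly in $L^1(R)$. By Mazur's theorem, after passing to convex combinations, both converge in norm.

Replace each $\xi_j$ by its real and imaginary parts. This leaves the sums in (9) unchanged. Now the $\xi_j$ are self-adjoint, and $d=\sum\xi_j^2$ satisfies $\|d-1\|_1\to0$. For $p=1_{[0,2]}(d)$,
$$\sum_j\|\xi_j-p\xi_jp\|_2^2\le2\tau(d(1-p))\le4\|d-1\|_1.$$
Replacing $\xi_j$ by $p\xi_jp$, we keep (9) and gain $\sum\xi_j^2\le2$.

Let $x=\sum_j\pm\xi_j$, with independent uniform signs. Since $|\tau(\xi_i\xi_j\xi_i\xi_j)|\le\tau(\xi_i^2\xi_j^2)$, we obtain
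$$\mathbb E\,\tau(x^4)\le3\,\tau\Big(\big(\textstyle\sum_j\xi_j^2\big)^2\Big)\le12,\qquad\mathbb E\|[a,x]\|_2^2\to0,\qquad\mathbb E\|Dx\|_2^2\to\kappa. \tag{10}$$

**Step 4: conclusion.** Suppose that $g_0$ acts trivially on $R_{\omega,\alpha}$. If $(y_n)$ is a bounded central sequence, then $(\alpha_f(y_n))$ is central, and its orbit maps are equicontinuous in operator norm. Hence $\lim_\omega\|Dy_n\|_2=0$.

By separability, for all $r,\varepsilon>0$ there are therefore a finite set $A$ of self-adjoint elements of $R$ and a constant $C$ such that
$$\|Dy\|_2^2\le\varepsilon+C\sum_{a\in A}\|[a,y]\|_2^2\qquad\text{whenever }\|y\|\le r.$$
Apply this to the truncation $y$ of $x$ to $[-r,r]$. We have $\|x-y\|_2^2\le\tau(x^4)/r^2$. Since truncation is 1-Lipschitz, the joint functional calculus of left and right multiplication by $x$ gives $\|[a,y]\|_2\le\|[a,x]\|_2$. Thus
$$\|Dx\|_2^2\le2\varepsilon+2C\sum_{a\in A}\|[a,x]\|_2^2+2\|D\|^2\tau(x^4)/r^2.$$
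By (10), $\kappa\le2\varepsilon+24\|D\|^2/r^2$. This is false for small $\varepsilon$ and large $r$. So every $g_0\ne1$ acts nontrivially on $R_{\omega,\alpha}$. ∎
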